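\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\OI}{\{0,1\}}
\newcommand{\PM}{\{\pm1\}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ApMa}{\widetilde{\mathit{Maj}}}
\newcommand{\GHD}{\mathit{GHD}}
\newcommand{\Rx}{R^{\oplus}}
\newcommand{\Rc}{R^{cc}}
\newcommand{\bRx}{\overline{R^{\oplus}}}
\newcommand{\bRc}{\overline{R^{cc}}}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\dens}{dens}

\title{Unambiguous complexity of approximate majority:\\ above the square root, below linear}
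\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the \emph{unambiguous} (pseudo-deterministic) parity-query complexity of \emph{approximate majority} is $\Omega(n^{2/3})$, improving Gavinsky's $\Omega(\sqrt n)$. The bound holds even in two-party communication, for the \emph{gap Hamming distance} problem, where the previous bound was $\Omega(\log\log n)$. We also show that neither complexity is linear: $O(n^{8/9}\log^2 n)$ parity queries suffice, and so do $n^{3/4+o(1)}$ bits of communication. This disproves a conjecture of G\"o\"os, Harms, Riazanov, Sofronova, Sokolov and Yuan.
\end{abstract}

\section{Introduction}

A \emph{parity-query} protocol learns about its input $z\in\OI^n$ by asking for sums of coordinates modulo~$2$. A \emph{communication} protocol is run by two players, Alice holding $x$ and Bob holding $y$. When $z=x\oplus y$, the players can answer a parity query by exchanging two bits, so lower bounds for communication apply to parity queries too.

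In the \emph{approximate majority} problem one must tell strings of weight at most $n/3$ from strings of weight at least $2n/3$, and either answer is acceptable in between. Looking at one random coordinate solves it in both models, but on a balanced input the resulting answer is a coin toss. A randomised protocol is \emph{unambiguous}, or \emph{pseudo-deterministic}, if every input has a single acceptable answer that is returned with probability at least $2/3$. Equivalently, the protocol computes a total function that agrees with the problem.

Gavinsky~\cite{Gav24} proved that an unambiguous protocol for approximate majority makes $\Omega(\sqrt n)$ parity queries. G\"o\"os et al.~\cite{GHRSSY} conjectured that the truth is $\Omega(n)$, even for communication. We will see that it lies strictly between the two.

\subsection{Technical challenges}

The argument of~\cite{Gav24} maintains an affine subspace on which the computed function is mostly $0$, and it alternates two moves. Setting random coordinates to $1$ raises the weight, but erodes the share of zeros. Passing to a leaf of the protocol restores that share, but costs $k$ dimensions, where $k$ is the complexity. About $n/k$ coordinates can be set per round without meeting the queries. So there are about $k$ rounds, and the outcome is $k^2\in\Omega(n)$.

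The \emph{first challenge} is to take longer steps. One expects a protocol of complexity $k$ to overlook a bias well below $1/\sqrt k$, even if it does read some biased coordinates. This suggests $\sqrt k$ rounds and the bound $k^{3/2}\in\Omega(n)$.

The \emph{second challenge} is that the leaves of communication protocols are arbitrary rectangles. Inside a rectangle shaped by many earlier rounds, a few more bits may reveal a great deal about $|x\oplus y|$. The known polynomial bounds~\cite{GHRSSY,Wat26} regain control by replacing each XOR with an inner product of logarithmic length, which changes the problem.

The \emph{third challenge} concerns upper bounds. A promise problem can be made total by supplying, as part of the input, a proof that the promise holds~\cite{Gav26,WW26}. The input of approximate majority contains no such proof.

\subsection{An extremal principle}

As explained in~\cite{Gav24}, no single input distribution is hard for all the functions that agree with an easy relation. We let the function choose its own distribution, by \emph{maximising a score}. The maximum is taken over rectangles and also over exponential tilts of the two players' inputs. The score rewards large measure and, much more strongly, a large share of zeros. Since no tilt can improve an optimal rectangle, both of its sides are sub-Gaussian, and this is enough to meet the first two challenges.

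For the third one we make the input reveal a proof. Our function takes a sequence of votes on subsets of coordinates, and each subset is selected by algebraic checksums of the earlier ones. The votes are predictable unless some selected subset has atypical weight. Atypical subsets are rare and can be noticed in a random sample of the input. Having noticed one, the protocol learns the checksums that would have selected it, and can use them to verify the earlier votes.

\subsection*{This work}

We prove the following about the unambiguous complexity of approximate majority.
\begin{itemize}
\item It is $\Omega(n^{2/3})$, both for parity queries and for communication (Theorem~\ref{t_low}). In particular, a problem of constant randomised communication complexity can have polynomial unambiguous complexity.
\item It is $O(n^{8/9}\log^2n)$ for parity queries (Theorem~\ref{t_par}) and $n^{3/4+o(1)}$ for communication (Theorem~\ref{t_com}). Either bound refutes the conjecture of~\cite{GHRSSY}.
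\end{itemize}
The exact exponents remain open.

\subsection*{Prior work}

Pseudo-deterministic algorithms go back to Gat and Goldwasser~\cite{GG11}; our terminology is that of~\cite{Gav24}. For the two-party version of approximate majority, Blondal et al.~\cite{BHHLT} obtained the lower bound $\Omega(\log\log n)$. G\"o\"os et al.~\cite{GHRSSY} extended Gavinsky's argument to approximate majority composed with inner products, separating randomised from unambiguous communication by $O(\log n)$ versus roughly $\sqrt n$. Watson~\cite{Wat26} matched this separation with a zero-error upper bound. Wang and Wu~\cite{WW26}, building on~\cite{Gav26}, showed that an easy total function need not have large monochromatic rectangles, so the absence of such rectangles cannot by itself give our lower bound.

We borrow several ideas. Raising the weight while using the protocol to preserve the zeros is the strategy of~\cite{Gav24}. Lemma~\ref{l_corr} is a sub-Gaussian version of the level-one Fourier bound of Girish, Sinha, Tal and Wu~\cite{GSTW}, and its proof adapts their martingale with clean-up messages. Our checksums are variants of the Merlin--Arthur protocol of Aaronson and Wigderson~\cite{AW09}; the related fully linear proofs of~\cite{BBCGI} are the tool of~\cite{Gav26,WW26}. Producing a proof gradually, as we do for Theorem~\ref{t_com}, is in the spirit of incrementally verifiable computation~\cite{Val08,NPR19,CHKPRR}.

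\section{Preliminaries and definitions}

We write $\log$ for the binary logarithm and $\ln$ for the natural one, and we measure entropy in nats. Strings in $\OI^n$ are identified with subsets of $[n]=\{1,\dots,n\}$, so $|z|$ is the Hamming weight. The Euclidean norm is $\norm\cdot$. All asymptotic notation hides absolute constants, and $n$ is assumed to be sufficiently large.

\begin{fact}[Chernoff--Hoeffding~\cite{Hoe63}]\label{f_ch}
Let $N$ be binomial or hypergeometric, with $\E N\le\mu$. For every $t>0$,
\[
\Pr\big[|N-\E N|\ge t\big]\le 2\exp\big(-t^2/(2\mu+t)\big).
\]
\end{fact}

\subsection{Queries, communication and unambiguity}

\begin{definition}[$\Rx$ and $\Rc$]
A deterministic \emph{parity-query protocol} adaptively asks for values $\bigoplus_{i\in S}z_i$, and its cost is the worst-case number of queries. A deterministic \emph{communication protocol} has as its cost the worst-case number of bits exchanged, and its output is determined by the transcript. A \emph{randomised} protocol of cost $k$ is a distribution over deterministic ones of cost at most $k$. For a problem $g$, we let $\Rx(g)$ and $\Rc(g)$ be the least cost, in the respective model, of giving an acceptable answer with probability at least $2/3$ on each input.
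\end{definition}

The inputs that produce a given transcript of a deterministic communication protocol form a \emph{rectangle} $A\times B$. Hence independent inputs remain independent when conditioned on a transcript.

\begin{definition}[unambiguous complexity]
A total function is \emph{consistent} with $g$ if its value on each input is acceptable for $g$. We let $\bRx(g)$ and $\bRc(g)$ be the minima of $\Rx(f)$ and $\Rc(f)$ over all $f$ consistent with $g$.
\end{definition}

\subsection{Tasks to consider}

\begin{definition}[$\ApMa$ and $\GHD$]
In the problem $\ApMa$ with input $z\in\OI^n$, the answer $0$ is acceptable when $|z|<2n/3$ and the answer $1$ is acceptable when $|z|>n/3$. In the \emph{gap Hamming distance} problem $\GHD$, Alice and Bob receive $x,y\in\OI^n$ and must solve $\ApMa$ on $z=x\oplus y$.
\end{definition}

Both problems have randomised complexity $O(1)$. Simulating the queries gives
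\begin{equation}\label{e_sim}
\bRc(\GHD)\le 2\cdot\bRx(\ApMa).
\end{equation}
Note that a function consistent with $\GHD$ need not be a function of $x\oplus y$.

\section{Some properties of rectangles}\label{s_rect}

Call a finitely supported random vector $X\in\RR^m$ \emph{tame} if $\E X=0$ and
\[
\E e^{\ip hX}\le 16\,e^{2\norm h^2}\qquad\text{for all }h\in\RR^m .
\]
Since $t^2\le e^t+e^{-t}$, a tame vector satisfies
\begin{equation}\label{e_var}
\E\ip hX^2\le 32e^2<400\qquad\text{whenever }\norm h=1 .
\end{equation}

\begin{lemma}[Small correlation with the inner product]\label{l_corr}
Let $X,Y\in\RR^m$ be independent and tame. Let $G$ be a Boolean function on the product of their supports, with $\Rc(G)\le k$ and $k\ge1$. Then
\[
\big|\E\big[G(X,Y)\cdot\ip XY\big]\big|\in O(\sqrt k).
\]
\end{lemma}

For uniformly random sign vectors a bound of this kind is proved in~\cite{GSTW}. What matters for us is that the coordinates of $X$ may be dependent, as may those of $Y$, and that the entropy of the vectors plays no role.

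\begin{proof}
First take a deterministic protocol of cost $\ell\ge1$ and any real-valued $D$ determined by its transcript. We claim that
\begin{equation}\label{e_det}
\big|\E[D\cdot\ip XY]\big|\le O(\sqrt\ell)\cdot\sqrt{\E D^2}.
\end{equation}

At a node of a protocol tree, let $\xi,\eta$ be the conditional means of $X,Y$ and let $\Sigma_X,\Sigma_Y$ be their conditional covariance matrices. Nodes of probability zero are ignored. Call a player \emph{calm} if all eigenvalues of that player's matrix are at most $400$. By~\eqref{e_var}, both players are calm at the root.

We refine the protocol by inserting \emph{extra messages}. Suppose that Alice has just sent a bit. As long as she is not calm, she takes a unit eigenvector $h$ of $\Sigma_X$ with eigenvalue $\sigma^2>400$, determined by the current node, and announces the integer $N$ nearest to $\ip h{X-\xi}$. Bob does the same after each of his bits. The variable $N$ is not constant, so every extra message shrinks a finite support and the refined protocol terminates. A message affects only the speaker's conditional distribution. Therefore \emph{the listener is always calm}.

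For each message, let $\delta$ be the change that it causes in the speaker's conditional mean. Let $\Gamma$ be the expected sum of $\norm\delta^2$ over all messages. The means are martingales that start at $0$, so $\Gamma=\E[\norm\xi^2+\norm\eta^2]$, evaluated at the leaf.

We first bound $\Gamma$. Given $N$, the value $\ip hX$ lies in an interval of length $1$, so an extra message has $\E\norm\delta^2\ge\sigma^2-1/4$. Comparing the law of $N$ with the distribution $2^{-|j|}/3$ on the integers shows that its entropy is at most
\[
\ln3+\ln2\cdot\E|N|\le\sigma+2\le(\sigma^2-1/4)/16 .
\]
By the chain rule, the entropy $H$ of the refined transcript satisfies $H\le\ell+\Gamma/16$. Now consider a leaf whose two sides have probabilities $p$ and $p'$. Jensen's inequality and tameness give $p\,e^{\ip h\xi}\le16e^{2\norm h^2}$ for every $h$. Taking $h=\xi/4$ yields $\norm\xi^2\le8\ln(16/p)$, and likewise $\norm\eta^2\le8\ln(16/p')$. The leaf has probability $pp'$, so
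\[
\Gamma\le8H+16\ln16\le8\ell+\Gamma/2+16\ln16,
\]
and $\Gamma\in O(\ell)$.

Next consider the quantity
\[
J=\ip\xi\eta^2+\eta^{\mathsf T}\Sigma_X\,\eta+\xi^{\mathsf T}\Sigma_Y\,\xi ,
\]
which vanishes at the root. When Alice speaks, $\eta$ and $\Sigma_Y$ stay fixed. The first two terms add up to the conditional expectation of $\ip X\eta^2$, so their sum is unchanged on average. The last term grows on average by $\E[\delta^{\mathsf T}\Sigma_Y\delta]\le400\E\norm\delta^2$, because Bob is calm. Bob's messages are symmetric. Thus, at the leaf,
\[
\E\ip\xi\eta^2\le\E J\le400\,\Gamma\in O(\ell).
\]
By conditional independence, $\E[D\ip XY]=\E[D\ip\xi\eta]$, and~\eqref{e_det} follows from the Cauchy--Schwarz inequality.

It remains to deal with the error of the randomised protocol. For $j\ge1$, amplifying it and fixing the coins gives a deterministic protocol of cost $O(jk)$ whose output $G_j$ differs from $G(X,Y)$ with probability at most $4^{-j}$. Put $G_0=0$ and $D_j=G_j-G_{j-1}$. Then $D_j$ is determined by the transcript of a protocol of cost $O(jk)$, and $\E D_j^2\le5\cdot4^{-j}$. The supports are finite, so $G_j=G$ for all large $j$. By~\eqref{e_det},
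\[
\big|\E[G\ip XY]\big|\le\sum_{j\ge1}O\big(2^{-j}\sqrt{jk}\big)=O(\sqrt k).\qedhere
\]
\end{proof}

For the rest of this section, fix $F:\PM^n\times\PM^n\to\OI$ and an integer $k\ge1$ with $\Rc(F)\le k$. Put $a=3k+4$. For $0\le s\le t$ let $\psi(s,t)=s^a/t^{a-1}$, with $\psi(0,0)=0$. Differentiation in $\phi$ shows that
\begin{equation}\label{e_psi}
\psi(s,t)=\max_{0\le\phi\le1}\ \phi^{a-1}\big(as-(a-1)\phi t\big),
\end{equation}
the maximum being attained at $\phi=s/t$. In particular, $\psi$ is positively homogeneous and sub-additive.

\begin{definition}[configurations and their score]\label{d_conf}
A \emph{configuration of dimension $m$} consists of
\begin{itemize}
\item a function $G:\PM^m\times\PM^m\to\OI$, obtained from $F$ by choosing $n-m$ coordinates $i$ and, for each of them, fixing $x_i$ and $y_i$ to \emph{equal} values;
\item sets $A,B\subseteq\PM^m$ and vectors $u,v\in\RR^m$.
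\end{itemize}
Let $w_u(x)=2^{-m}\exp(\ip ux-\norm u^2)$ and
\[
Z=\sum_{(x,y)\in A\times B}w_u(x)w_v(y),\qquad
Z_0=\sum_{\substack{(x,y)\in A\times B\\G(x,y)=0}}w_u(x)w_v(y).
\]
The \emph{score} of the configuration is $W=\psi(Z_0,Z)$.
\end{definition}

From $\cosh t\le e^{t^2/2}$ we get
\begin{equation}\label{e_decay}
W\le Z\le\exp\big(-(\norm u^2+\norm v^2)/2\big).
\end{equation}
There are finitely many choices of $G,A,B$, and the score is continuous in $u,v$, so the largest score in dimension $m$ is attained. Denote it by $e^{-g_m}$, where $g_m\in[0,\infty]$.

\begin{lemma}[Optimal configurations]\label{l_opt}
Let $g_m<\infty$ and take a configuration of dimension $m$ with the largest score. Draw $x\in A$ and $y\in B$ independently, with probabilities proportional to $w_u$ and $w_v$. Let $\bar x,\bar y$ be their means, let $\phi=\Pr[G(x,y)=0]$ and let $\phi_x=\Pr_y[G(x,y)=0]$. Then
\begin{enumerate}
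\item[(a)] $\phi\ge1/2$;
\item[(b)] $\phi_x\ge(1-1/a)\phi$ for every $x\in A$, and $\Var\phi_x\le1/a$;
\item[(c)] $x-\bar x$ is tame, and $\norm{\bar x}^2\le16g_m+12$.
\end{enumerate}
The analogues of (b) and (c) hold for $y$.
\end{lemma}

The point is that the constants in the definition of tameness do not depend on $g_m$. However small the optimal rectangle is, Lemma~\ref{l_corr} applies to it at full strength.

\begin{proof}
Note that $\phi=Z_0/Z$ and $W=Z\phi^a=Z_0\phi^{a-1}$.

(a) The function $G$ inherits a randomised protocol of cost $k$ from $F$. For each value of the coins, the leaves labelled $0$ cut at most $2^k$ disjoint rectangles out of $A\times B$. With the same $G,u,v$, each of them has score at most $W$. Let $s$ and $t$ be the sums of their values of $Z_0$ and $Z$, averaged over the coins. Correctness of the protocol gives $s\ge\frac23Z_0$ and $t-s\le\frac13(Z-Z_0)$, so $s/t\ge2\phi/(1+\phi)$. By homogeneity and sub-additivity,
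\[
2^kW\ge\psi(s,t)=s\,(s/t)^{a-1}\ge\frac23\,W\Big(\frac2{1+\phi}\Big)^{3(k+1)}.
\]
If $\phi<1/2$, then $(2/(1+\phi))^3>2$ and this inequality fails.

(b) Now let $s$ and $t$ be the contributions of a single $x\in A$ to $Z_0$ and $Z$, so that $\phi_x=s/t$. Deleting $x$ cannot increase the score. By~\eqref{e_psi},
\[
W\ge\psi(Z_0-s,Z-t)\ge W-\phi^{a-1}\big(as-(a-1)\phi t\big),
\]
which gives $\phi_x\ge(1-1/a)\phi$. The variable $\phi_x-(1-1/a)\phi$ therefore lies in $[0,1]$. Its mean is $\phi/a$, so its variance is at most $1/a$.

(c) Replace $u$ by $u+h$. This multiplies $Z$ by $\E\exp(\ip h{x-2u}-\norm h^2)$. It replaces $\phi$ by another average of the same numbers $\phi_x$, so by (b) it multiplies $\phi^a$ by at least $(1-1/a)^a\ge1/4$. The score cannot increase, hence
\[
\E e^{\ip h{x-2u}}\le4e^{\norm h^2}\qquad\text{for all }h .
\]
Jensen's inequality with $h=(\bar x-2u)/2$ gives $\norm{\bar x-2u}^2\le4\ln4$. Consequently $\ip h{2u-\bar x}\le\norm h^2+\ln4$ for all $h$, and $x-\bar x$ is tame. Finally, $\norm u^2\le2g_m$ by~\eqref{e_decay}, so $\norm{\bar x}^2\le8\norm u^2+8\ln4\le16g_m+12$.
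\end{proof}

\begin{lemma}[Fixing one more coordinate]\label{l_step}
There is an absolute constant $C\ge1$ such that, whenever $m\ge C(g_m+k^{3/2})$,
\[
g_{m-1}\le g_m+\frac{C(g_m+k^{3/2})}m .
\]
\end{lemma}

The term $k^{3/2}$ is the product of the exponent $a$, which was needed for Lemma~\ref{l_opt}(a), and the bound $\sqrt k$ of Lemma~\ref{l_corr}.

\begin{proof}
Keep the configuration and the notation of Lemma~\ref{l_opt}, and let
\[
\gamma=\frac{\E\ip xy}m=\frac{\ip{\bar x}{\bar y}}m,\qquad
\gamma_0=\frac{\E[\ip xy\mid G(x,y)=0]}m .
\]
By part (c), $m|\gamma|\le16g_m+12$. Writing $X=x-\bar x$ and $Y=y-\bar y$, we have
\[
m\phi\,(\gamma_0-\gamma)=\E\Big[(1-G(x,y))\cdot\big(\ip X{\bar y}+\ip{\bar x}Y+\ip XY\big)\Big].
\]
The first of the three terms equals $\E[(\phi_x-\phi)\ip X{\bar y}]$. By part (b) and~\eqref{e_var}, its absolute value is at most $20\norm{\bar y}/\sqrt a$. The second term is symmetric, and the third is $O(\sqrt k)$ in absolute value by Lemma~\ref{l_corr}. Parts (a) and (c) now give
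\begin{equation}\label{e_gamma}
m|\gamma|+am|\gamma_0-\gamma|\le O\big(g_m+1+\sqrt{a(g_m+1)}+a\sqrt k\big)\le O(g_m+k^{3/2}).
\end{equation}
For large enough $C$, the assumption on $m$ implies $|\gamma|,|\gamma_0|\le1/2$.

For $i\in[m]$ and $r\in\PM$, form a configuration of dimension $m-1$ as follows. Fix $x_i=y_i=r$ in $G$, keep the elements of $A$ and $B$ whose $i$-th coordinate is $r$, and delete that coordinate from them and from $u,v$. Let $Z^{i,r}$ and $Z_0^{i,r}$ be its two sums, and let
\[
\lambda_{i,r}=\frac1{2m}\exp\big(r(u_i+v_i)-u_i^2-v_i^2\big).
\]
Since $\cosh(u_i+v_i)\le\exp(u_i^2+v_i^2)$, we have $\sum_{i,r}\lambda_{i,r}\le1$. The definition of the weights gives $\lambda_{i,r}Z^{i,r}=\frac2m\,Z\cdot\Pr[x_i=y_i=r]$. The same identity holds for $Z_0$, with the probability conditioned on $G(x,y)=0$. Therefore
\[
\sum_{i,r}\lambda_{i,r}Z^{i,r}=(1+\gamma)Z,\qquad
\sum_{i,r}\lambda_{i,r}Z_0^{i,r}=(1+\gamma_0)Z_0 .
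\]
By homogeneity and sub-additivity of $\psi$,
\[
e^{-g_{m-1}}\ge\sum_{i,r}\lambda_{i,r}\,\psi(Z_0^{i,r},Z^{i,r})
\ge e^{-g_m}(1+\gamma)\Big(\frac{1+\gamma_0}{1+\gamma}\Big)^a .
\]
The function $\ln(1+t)$ is $2$-Lipschitz on $[-1/2,1/2]$, so $g_{m-1}\le g_m+2|\gamma|+2a|\gamma_0-\gamma|$. Now apply~\eqref{e_gamma}.
\end{proof}

\section{Unambiguous complexity of approximate majority: the lower bound}

\begin{theorem}[Lower bound]\label{t_low}
\[
\bRc(\GHD)\in\Omega(n^{2/3})\qquad\text{and}\qquad\bRx(\ApMa)\in\Omega(n^{2/3}).
\]
\end{theorem}

The best score starts at $e^{-O(k)}$, and by Lemma~\ref{l_step} it decays slowly as coordinates are fixed. Yet it must reach zero by the time that two thirds of them have been fixed.

\begin{proof}
By~\eqref{e_sim}, it is enough to prove the first bound. Let $F$ be consistent with $\GHD$ and let $k=\Rc(F)\ge1$. Encode a bit $b$ as $(-1)^b$ on Alice's side and as $-(-1)^b$ on Bob's side. Then $F(x,y)=1$ if the sign vectors $x,y$ agree in at least $2n/3$ places, and $F(x,y)=0$ if they agree in at most $n/3$ places. The function $1-F(x,-y)$ has the same properties and the same complexity, so we may assume that $F$ vanishes on at least half of all pairs.

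Apply Section~\ref{s_rect} to $F$, and put $h_m=g_m+k^{3/2}$. The configuration with $A=B=\PM^n$ and $u=v=0$ has score at least $2^{-a}$, so
\[
h_n\le(3k+4)\ln2+k^{3/2}\le6k^{3/2}.
\]
By Lemma~\ref{l_step}, if $m>n/3$ and $Ch_m\le n/3$, then $h_{m-1}\le(1+3C/n)\,h_m$.

Suppose that $18Ce^{3C}k^{3/2}\le n$. Downward induction on $m$ then gives
\[
h_m\le(1+3C/n)^{n-m}\cdot6k^{3/2}\le6e^{3C}k^{3/2}\le\frac n{3C}
\]
for all $m\ge\lfloor n/3\rfloor$. But in dimension $\lfloor n/3\rfloor$ at least $2n/3$ coordinates have been fixed to agree. So every $G$ is identically $1$, every score is zero, and $h_{\lfloor n/3\rfloor}=\infty$. This contradiction shows that $k^{3/2}>n/(18Ce^{3C})$.
\end{proof}

\section{Unambiguous complexity of approximate majority: the upper bounds}

Both of our protocols compute functions of the following form. Throughout, $z\in\OI^n$ is the input of $\ApMa$ (in the two-party case $z=x\oplus y$) and $p=|z|/n$.

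\begin{definition}[recorded walk]\label{d_walk}
Let $T$ be odd, let $\Delta=1/(12T)$ and let $s\le n$. Let $\Lambda$ be an alphabet in which every letter $\lambda$ declares a real number $\dens(\lambda)$. The words over $\Lambda$ of length at most $T$ are called \emph{nodes}; they form a tree rooted at the empty word.
\begin{itemize}
\item Every node $\nu$ has a \emph{threshold} $\theta_\nu$, which is $1/2$ at the root. If $\dens(\lambda)\ge\theta_\nu$, the step from $\nu$ to $\nu\lambda$ \emph{votes} $1$ and $\theta_{\nu\lambda}=\theta_\nu-\Delta$. Otherwise it votes $0$ and $\theta_{\nu\lambda}=\theta_\nu+\Delta$.
\item Every \emph{inner} node $\nu$, that is, one of length less than $T$, has a set $S_\nu\subseteq[n]$ of size $s$, fixed in advance. Let $p_\nu=|z\cap S_\nu|/s$.
\item A \emph{recording rule} assigns to every input and inner node $\nu$ a letter $\rec(\nu)$ with $\dens(\rec(\nu))=p_\nu$.
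\end{itemize}
The \emph{true path} of an input starts at the root and goes from each $\nu$ to its child $\nu\rec(\nu)$. Its nodes are called \emph{true}. The \emph{value} of the walk is the majority of the $T$ votes on the true path.
\end{definition}

The value is a total function of the input. As long as $p_\nu$ stays close to $p$, the threshold runs away from $p$ and the votes repeat themselves. The sets on a path may cover most of the input, so the difficulty is to find out, without reading them all, whether the threshold ever turns back.

\begin{lemma}[Evaluating a recorded walk]\label{l_walk}
There is an absolute constant $C_0$ for which the following holds in both models. Let
\[
C_0n/T\le s\le n,\qquad|\Lambda|\le2^\ell,\qquad\log n\le\ell\le s/(C_0T^2).
\]
Suppose that for every choice of the sets $S_\nu$ there is a recording rule that allows each of the following at cost at most $c$:
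\begin{enumerate}
\item[(i)] computing $\rec(\nu)$ for a given inner node $\nu$;
\item[(ii)] deciding, with error at most $1/n$, whether a given node is true.
\end{enumerate}
Then for some choice of the sets the value of the walk is consistent with approximate majority and has randomised complexity $O(\ell T^3+c\log n)$.
\end{lemma}

In (ii) the whole node is given, together with any checksums that its letters contain. The lemma says that a node worth testing can be \emph{found}.

\begin{proof}
Let $\rho=C_0\ell T^2/s$. Then $\rho\le1$, $\rho n\le\ell T^3$ and $\rho s\Delta^2=C_0\ell/144$. Choose the sets $S_\nu$ uniformly and independently. We show that two properties hold with probability $1-o(1)$ when $C_0$ is large enough, and then give the protocol.

\emph{First property: consistency.} For fixed $z$ and $\nu$, Fact~\ref{f_ch} bounds the probability of $|p_\nu-p|\ge1/12$ by $2e^{-s/300}$. The probability that this happens for some $z$ at half or more of the $T$ inner nodes of some root-to-leaf path is at most
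\[
2^n\cdot2^{\ell T}\cdot2^T\cdot\big(2e^{-s/300}\big)^{T/2}=o(1).
\]
All thresholds lie in $[5/12,7/12]$. So if $p\le1/3$ or $p\ge2/3$, every wrong vote on the true path requires $|p_\nu-p|\ge1/12$. Outside the event above, the majority of the votes is therefore right.

\emph{Second property: few candidates.} For $w\subseteq[n]$ with $|w|\le2\rho n$, define the \emph{charge} of an inner node by
\[
\omega_w(\nu)=\left\lfloor\frac5\Delta\cdot\left|\frac{|w\cap S_\nu|}{\rho s}-\frac{|w|}{\rho n}\right|\right\rfloor .
\]
Call $\nu$ \emph{heavy} if every final segment of the path from the root to $\nu$, including $\nu$ itself, has total charge at least half the number of its nodes. Let $K_w$ consist of the heavy nodes and their ancestors. We claim that $|K_w|<n$ for all such $w$ simultaneously.

Build $K_w$ by adding the paths to the heavy nodes one at a time. Each addition is a final segment of such a path, so the total charge of $K_w$ is at least $|K_w|/2$. Now fix $w$ and put $L=2^{2\ell+10}$. The charges are independent, and for every integer $j\ge1$ Fact~\ref{f_ch}, with $\mu=2\rho s$ and $t=j\rho s\Delta/5$, gives
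\[
\Pr[\omega_w(\nu)\ge j]\le2\exp(-j\rho s\Delta^2/125)\le(2L)^{-j}.
\]
Thus $\E L^{\omega_w(\nu)}\le2$. By Markov's inequality, a fixed set of $r$ nodes has total charge at least $r/2$ with probability at most $2^rL^{-r/2}=2^{-(\ell+4)r}$. A subtree that contains the root and has $r$ nodes is described by an ordered tree and the letters on its edges, so there are at most $4^r2^{\ell r}$ of them. The claim therefore fails with probability at most $2^n\sum_{r\ge n}4^{-r}=o(1)$.

Fix sets that have both properties.

\emph{The protocol.} Put each coordinate into a set $R$ independently with probability $\rho$, using shared coins. Give up if $|R|>2\rho n$. Otherwise learn $w=z\cap R$, at cost $O(\ell T^3)$. The true path does not depend on $R$. So by Fact~\ref{f_ch}, with probability $1-o(1)$ the protocol does not give up and
\begin{equation}\label{e_est}
\left|\frac{|w|}{\rho n}-p\right|\le\frac\Delta{10},\qquad
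\left|\frac{|w\cap S_\nu|}{\rho s}-p_\nu\right|\le\frac\Delta{10}\quad\text{for all true inner nodes }\nu .
\end{equation}
Assume this. Let $\theta^*$ be a point of $1/2+\Delta\mathbb Z$ nearest to $p$, and let $D(\nu)=|\theta_\nu-\theta^*|/\Delta$. Each step changes the integer $D$ by $\pm1$. Call a true inner node \emph{inward} if the true step out of it decreases $D$.

We claim that every inward node $\nu$ is heavy. Clearly $D(\nu)\ge1$. By the voting rule, either $p_\nu\ge\theta_\nu>\theta^*$ or $p_\nu<\theta_\nu<\theta^*$. Hence $|p_\nu-p|\ge(D(\nu)-1/2)\Delta$, and~\eqref{e_est} gives
\[
\omega_w(\nu)\ge\lfloor5(D(\nu)-7/10)\rfloor\ge D(\nu)\ge1 .
\]
Consider a final segment of $r$ nodes ending at $\nu$, and let $b$ of its first $r-1$ nodes be inward. Then $D(\nu)\ge r-1-2b$. The charge of the segment is at least
\[
b+D(\nu)\ge\frac{2b+D(\nu)+1}2\ge\frac r2,
\]
as claimed.

Let $\nu^*$ be the first true node outside $K_w$. No descendant of $\nu^*$ is in $K_w$, so from $\nu^*$ onwards every step increases $D$, and all these steps cast the same vote. The word $\nu^*$ and, if it is an inner node, the letter $\rec(\nu^*)$ thus determine all $T$ votes.

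It remains to find $\nu^*$. The protocol knows $K_w$. If it is empty, then $\nu^*$ is the root. Otherwise maintain a connected part of $K_w$, initially all of it, that contains the last true node of $K_w$. Choose a node $\nu$ whose removal splits this part into components of at most half its size, and test $\nu$ using~(ii). If $\nu$ is not true, continue with the component of its parent. If it is true, find its true child using~(i). Either that child is outside $K_w$ and equals $\nu^*$, or we continue with its component. As $|K_w|<n$, this takes $O(\log n)$ iterations, and all the tests are answered correctly with probability $1-o(1)$.
\end{proof}

\begin{theorem}[Upper bound for parity queries]\label{t_par}
\[
\bRx(\ApMa)\in O(n^{8/9}\log^2n).
\]
\end{theorem}

Parity queries give access to arithmetic in characteristic $2$, where only the low binary digits of a Hamming weight have small degree. We verify these digits algebraically and the remaining ones by sampling.

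\begin{proof}
Let $T$ be the least odd integer with $T\ge n^{1/9}$. Put $b=T^7$, $h=\lceil C_0n/T^8\rceil\in\Theta(T)$ and $s=hb$. Let $M$ be the power of two in $[T^4,2T^4)$. Let $\FF$ be a field of characteristic $2$ with $n^3\le|\FF|<2n^3$, and fix distinct $\xi_1,\dots,\xi_h\in\FF$.

Given $\nu$, split the restriction of $z$ to $S_\nu$ into blocks $z^1,\dots,z^h\in\OI^b$. Let $V_\nu$ be the vector of $b$ polynomials over $\FF$, of degree less than $h$, with $V_\nu(\xi_j)=z^j$ for all $j$. For any fixed $\xi\in\FF$, the vector $V_\nu(\xi)$ is an $\FF_2$-linear function of $z$, so it can be found with $O(b\log n)$ parity queries. Let $e_r$ denote the elementary symmetric polynomial of degree $r$ in $b$ variables, and put
\[
P_{\nu,i}=e_{2^i}(V_\nu)\qquad\text{for }0\le i<\log M .
\]
This polynomial has degree less than $2^ih$. Its value at $\xi_j$ is $\binom{|z^j|}{2^i}\bmod2$, which by Lucas' theorem is the $i$-th binary digit of $|z^j|$.

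A letter consists of $h$ integers from $\{0,\dots,b\}$ and, for each $i<\log M$, a polynomial of degree less than $2^ih$. It declares the sum of its integers divided by $s$. Let $\rec(\nu)$ consist of the weights $|z^j|$ and the polynomials $P_{\nu,i}$. We can take $\ell\in\Theta(Mh\log n)=\Theta(T^5\log n)$. Since $s\in\Theta(T^8)$, the numerical conditions of Lemma~\ref{l_walk} hold. Task~(i) takes $s$ queries.

For task~(ii) we check, for every proper prefix $\nu$ of the given node, that the letter after it is $\rec(\nu)$:
\begin{enumerate}
\item For a random $\xi\in\FF$, query $V_\nu(\xi)$ and compare the values of the listed polynomials at $\xi$ with $e_{2^i}(V_\nu(\xi))$.
\item Check that the values of the listed polynomials at each $\xi_j$ are the low binary digits of the $j$-th listed weight.
\item Estimate each $|z^j|$ from $O((b/M)^2\log n)$ random positions, so that the estimate is off by less than $M/2$ with probability at least $1-n^{-3}$. Check that the listed weight differs from the estimate by less than $M/2$.
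\end{enumerate}
Suppose that all the estimates are accurate. Then correct letters pass. A letter with a wrong polynomial passes the first check with probability at most $Mh/|\FF|\le n^{-2}$. If the polynomials are right, the second check makes each listed weight congruent to the real one modulo $M$, and the third makes their difference smaller than $M$, so they are equal. There are at most $Th$ estimates, so the error is below $1/n$. The number of queries is
\[
O\big(T\cdot(b+h(b/M)^2)\cdot\log n\big)=O(T^8\log n).
\]
Lemma~\ref{l_walk} now gives the bound $O(T^8\log^2n)$.
\end{proof}

\begin{theorem}[Upper bound for communication]\label{t_com}
\[
\bRc(\GHD)\le n^{3/4}\cdot2^{O(\sqrt{\log n})}.
\]
\end{theorem}

Two players can work in large characteristic, where a Hamming distance is an inner product and has degree two. This lets all the steps of the walk share one polynomial. Its values are spread over the letters so that each letter is short, while every prefix of the path can already be verified.

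\begin{proof}
Let $T$ be the least odd integer with $T\ge n^{1/4}$, and let $s=\lceil C_0n/T\rceil$. Put $d=\lceil\sqrt{\log T}\rceil$ and $B=2^d$, so that $B^d\ge T$. Let $q$ be a prime in $(n^2,2n^2]$. Consider the grid $\mathcal G=\{0,\dots,2B-1\}^d\subset\FF_q^d$, and give each point $g\in\mathcal G$ the \emph{time}
\[
\tau(g)=\sum_{i=1}^dg_iB^{i-1}.
\]
At most $2^d$ points share a time, because $\tau(g)$ and $g_1,\dots,g_{i-1}$ determine $g_i$ modulo $B$.

For $0\le j<T$, let $g^j$ be the unique point of $\{0,\dots,B-1\}^d$ with time $j$. Let $L_j$ be the polynomial over $\FF_q$, of degree less than $B$ in each variable, that equals $1$ at $g^j$ and $0$ on the rest of $\{0,\dots,B-1\}^d$. It is a product of univariate Lagrange polynomials. So if $g\in\mathcal G$ and $L_j(g)\ne0$, then for every $i$ either $g_i=g^j_i$ or $g_i\ge B>g_i^j$. Hence
\begin{equation}\label{e_causal}
L_j(g)=0\qquad\text{for all }g\in\mathcal G\text{ with }\tau(g)<j .
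\end{equation}

Let $\nu$ be a node of length $t$, and let $\nu_j$ be its prefix of length $j$. Whenever $\nu_j$ is inner, Alice knows the vector $\alpha_j=((-1)^{x_i})_{i\in S_{\nu_j}}\in\FF_q^s$, and Bob knows the vector $\beta_j$ defined likewise from $y$. For $r\le t$ with $r<T$, put
\[
P_r=\Big\langle\sum_{j\le r}L_j\alpha_j,\ \sum_{j\le r}L_j\beta_j\Big\rangle .
\]
This polynomial has degree less than $2B$ in each variable. The players can evaluate it at any point of $\FF_q^d$ by exchanging $O(s\log n)$ bits.

If $t<T$, let $\rec(\nu)$ list the values $P_t(g)$ at all points $g\in\mathcal G$ of time $t$, starting with $g^t$ and padded with zeros to length $2^d$. The first entry is $\ip{\alpha_t}{\beta_t}=s(1-2p_\nu)$. As $q>2s$, it determines $p_\nu$, and we define $\dens$ accordingly. We can take $\ell\in\Theta(2^d\log n)$, and the numerical conditions of Lemma~\ref{l_walk} hold. Task~(i) costs $O(2^ds\log n)$.

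For task~(ii), let $t\ge1$ and $\mathcal G_t=\{g\in\mathcal G:\tau(g)<t\}$. The word $\nu$ lists one value for each point of $\mathcal G_t$, and its padding can be checked without communication. By~\eqref{e_causal}, $P_{\tau(g)}(g)=P_{t-1}(g)$ for all $g\in\mathcal G_t$. So a correctly padded $\nu$ is true if and only if the listed values agree with $P_{t-1}$ on $\mathcal G_t$.

Call a set of the form $\{0,\dots,2B-1\}^i\times\{(g_{i+1},\dots,g_d)\}$ a \emph{box of rank $i$}, where $0\le i\le d$. The boxes form a $2B$-ary tree under inclusion. Call a box \emph{split} if it meets both $\mathcal G_t$ and its complement. The times in a box of rank $i$ lie in $[\sigma,\sigma+3B^i)$, where $\sigma=\tau(0,\dots,0,g_{i+1},\dots,g_d)$ is a multiple of $B^i$. A split box has $t-3B^i<\sigma<t$, which leaves at most three values of $\sigma$. So there are at most $3\cdot2^d$ split boxes of each rank $i\ge1$. Since $\mathcal G$ has a point of time $B^d\ge t$, we have $\mathcal G_t\ne\mathcal G$, and every maximal box inside $\mathcal G_t$ is a child of a split box. Thus $\mathcal G_t$ is a union of at most $6dB2^d$ boxes.

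For each of these boxes, of rank $i$ say, the players interpolate the listed values by a polynomial in $i$ variables, of degree less than $2B$ in each. They compare it with $P_{t-1}$ at a random point of $\FF_q^i\times\{(g_{i+1},\dots,g_d)\}$. If the listed values on the box are right, the two polynomials coincide there. Otherwise, by the Schwartz--Zippel lemma, they agree at the chosen point with probability at most $2Bd/q\le1/n$.

Both tasks therefore cost $c\in O(dB2^ds\log n)$, and Lemma~\ref{l_walk} gives the bound $O(\ell T^3+c\log n)\le n^{3/4}\cdot2^{O(\sqrt{\log n})}$.
\end{proof}

Together, the three theorems give the following picture.

\begin{corollary}
While $\Rx(\ApMa)$ and $\Rc(\GHD)$ are in $O(1)$,
\[
\Omega(n^{2/3})\le\bRx(\ApMa)\le O(n^{8/9}\log^2n)
\qquad\text{and}\qquad
\Omega(n^{2/3})\le\bRc(\GHD)\le n^{3/4+o(1)}.
\]
\end{corollary}

\section{Conclusions}

The deterministic complexity of approximate majority is linear in both models~\cite{Gav24,GHRSSY}. So this one problem separates all three regimes polynomially: unambiguous protocols are much more expensive than general randomised ones, and still cheaper than deterministic ones. This contrasts with ordinary bit queries, where the unambiguous complexity is linear~\cite{Gav24}.

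\begin{question}
Is $\bRc(\GHD)$ equal to $n^{3/4\pm o(1)}$?
\end{question}

The exponent $3/4$ balances the cost $n/T$ of taking one vote against the cost $T^3$ of noticing atypical sets. Our lower bound has no counterpart of the second cost.

\begin{question}
Is $\bRx(\ApMa)$ polynomially larger than $\bRc(\GHD)$?
\end{question}

The protocol of Theorem~\ref{t_par} is the more expensive one because counting has high degree in characteristic $2$. We do not know whether this loss is necessary.

\end{document}
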